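# The Hausdorff dimension of the Hofstadter spectrum depends only on the tail of the continued fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma_\alpha$ be the spectrum of the critical almost Mathieu operator with irrational frequency $\alpha$. We prove a conjecture attributed to Bellissard: $\dim_H\Sigma_\alpha$ depends only on the tail of the continued fraction of $\alpha$, and is therefore constant for almost every $\alpha$. More precisely, Hofstadter's self-similarity maps are countably bi-Lipschitz outside sets of dimension zero. No arithmetic condition is needed. The proof starts from an argument against coexistence of quasi-periodic solutions, which we use to order the spectral gaps by height.

## 1. Introduction

The critical almost Mathieu operator acts on $\ell^2(\mathbb Z)$ by
$$(H_{\alpha,x}u)_n=u_{n+1}+u_{n-1}+2\cos 2\pi(x+n\alpha)\,u_n .$$
All frequencies in this paper are irrational. Write $\Sigma_\alpha$ for the spectrum, $N_\alpha$ for the integrated density of states, and $L_\alpha$ for the Lyapunov exponent.

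A conjecture attributed to Bellissard states that $\dim_H\Sigma_\alpha$ depends only on the tail of the continued fraction of $\alpha$, and hence is the same for almost every $\alpha$. This formulation is taken from the introduction of [BJK]; see also [LS, HLQZ].

### Previous results

- $\Sigma_\alpha$ has zero Lebesgue measure (Last [La], Avila–Krikorian [AK]).
- $\dim_H\Sigma_\alpha\le 1/2$ for every $\alpha$ (Becker–Jitomirskaya–Krasovsky [BJK]).
- The dimension is zero for frequencies that are exponentially well approximated by rationals (Avila–Last–Shamis–Zhou [ALSZ], extending Last–Shamis [LS]).
- The dimension is positive for a dense set of frequencies (Helffer–Liu–Qu–Zhou [HLQZ]). Qu and Wang [QW] recently obtained an almost sure lower bound.
- The self-similarity predicted by Azbel [Az] and Hofstadter [Ho] was established in semiclassical form, for large partial quotients, by Helffer and Sjöstrand [HS]. Buslaev and Fedotov [BF] developed an exact renormalization of the difference equation.

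To our knowledge, equality of the dimensions at two frequencies was known only when the spectra coincide or both dimensions vanish.

### New results

By Serret's theorem, the continued fractions of $\alpha$ and $\beta$ have a common tail exactly when
$$\beta=\frac{a\alpha+b}{c\alpha+d},\qquad a,b,c,d\in\mathbb Z,\quad ad-bc=\pm1. \tag{1}$$
In this situation put $\theta=|c\alpha+d|$, so that $\mathbb Z+\alpha\mathbb Z=\theta(\mathbb Z+\beta\mathbb Z)$.

**Theorem A.**

1. If (1) holds, then $\dim_H\Sigma_\alpha=\dim_H\Sigma_\beta$.
2. There is a constant $d_*$ such that $\dim_H\Sigma_\alpha=d_*$ for Lebesgue almost every $\alpha$.
3. For every $\alpha$ and every open interval $J$ meeting $\Sigma_\alpha$, we have $\dim_H(\Sigma_\alpha\cap J)=\dim_H\Sigma_\alpha$.

We do not determine $d_*$. For bounds on it, see [BJK, QW].

Call a bijection *countably bi-Lipschitz* if its domain is a countable union of sets on each of which it is bi-Lipschitz.

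**Theorem B.** Assume (1). Let $\gamma\in\mathbb Z+\alpha\mathbb Z$, and let $I\subset(0,1)\cap(\gamma,\gamma+\theta)$ be an open interval. After a set of Hausdorff dimension zero is removed from each of
$$\{E\in\Sigma_\alpha:N_\alpha(E)\in I\}\quad\text{and}\quad\{E'\in\Sigma_\beta:\gamma+\theta N_\beta(E')\in I\},$$
the relation $N_\alpha(E)=\gamma+\theta N_\beta(E')$ is a countably bi-Lipschitz bijection between them.

For $0<\alpha<1/2$, the choices $(\beta,\gamma)=(1/\alpha,0)$ and $(\alpha/(1-2\alpha),\alpha)$ give Hofstadter's rules for the side and central clusters.

For $m\ge1$, define the *height* of the $m$-th gap by
$$h_m(\alpha)=\max\{L_\alpha(E): E\in\mathbb R,\ N_\alpha(E)\equiv m\alpha \bmod 1\}.$$

**Theorem C.**

1. For every $\alpha$, $\ h_1(\alpha)>h_2(\alpha)>h_3(\alpha)>\dots>0$.
2. If (1) holds, there is a constant $C$ such that for all integers $m,n\ge1$,
$$n\le\theta m-C\ \Rightarrow\ h_m(\alpha)\le\theta h_n(\beta),\qquad n\ge\theta m+C\ \Rightarrow\ h_m(\alpha)\ge\theta h_n(\beta).$$

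Positivity of all the $h_m$ is the critical case of the Dry Ten Martini Problem, recently settled by Borgnia and Faust (see the account in [BFL]). We recover that statement but do not claim it as new. What we need is the ordering and the scaling law.

### Method and credits

Puig [Pu], following Ince, shows that a collapsed gap would force two quasi-periodic solutions to coexist. He excludes this by passing to the three-term recurrence for their Fourier coefficients.

Our argument in §3 resembles this scheme but concerns the equation satisfied by the hyperbolic projection of a cocycle. At a local maximum of the Lyapunov exponent, within a suitable class of cocycles, the Fourier recurrence decouples. This produces a second solution, which cannot exist. The ordering of the heights follows.

Excluding critical points of the exponent inside gaps was proposed by Riedel [Ri]. Monotonicity of gap heights in the *coupling* is used in [BFL].

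In §4 we prove the version of Buslaev–Fedotov monodromization that we need. In §5 we pass from gap heights to dimension, using the comb maps of Akhiezer–Levin and Marchenko–Ostrovskii (see [EY]) and Loewner's equation.

## 2. Preliminaries

For analytic $A:\mathbb R/\mathbb Z\to SL_2(\mathbb R)$, let $L(\alpha,A)$ be the Lyapunov exponent of the cocycle $(x,v)\mapsto(x+\alpha,A(x)v)$.

If the cocycle is uniformly hyperbolic (UH), its unstable and stable directions are analytic maps $\mathbb R/\mathbb Z\to\mathbb{RP}^1$. They never meet, so they have the same degree. We call the absolute value of this degree the *label*.

Put
$$S_E(x)=\begin{pmatrix}E-2\cos2\pi x&-1\\1&0\end{pmatrix},\qquad\text{so that}\quad L_\alpha(E)=L(\alpha,S_E).$$
We use the following known facts.

**(F1)** [AS, BJ] $N_\alpha$ is continuous, and $dN_\alpha$ is an even probability measure with support $\Sigma_\alpha$. It depends only on $\pm\alpha \bmod 1$. The function $L_\alpha(z)=\int\log|z-t|\,dN_\alpha(t)$ is continuous on $\mathbb C$ and vanishes on $\Sigma_\alpha$. The set $\Sigma_\alpha\subset[-4,4]$ depends continuously on $\alpha$ in the Hausdorff metric.

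**(F2)** [Jo] For real $E$, $(\alpha,S_E)$ is UH if and only if $E\notin\Sigma_\alpha$. In that case $N_\alpha(E)\equiv\pm m\alpha \bmod 1$, where $m$ is the label.

**(F3)** [Av] The function $\epsilon\mapsto L(\alpha,A(\cdot+i\epsilon))$ is even, convex and piecewise affine, with slopes in $2\pi\mathbb Z$. If it is affine near $0$ and $L(\alpha,A)>0$, then the cocycle is UH.

**(F4)** The exponent is upper semicontinuous in $A$. The set of UH cocycles is open, and the label is locally constant on it. On this set $L$ is smooth, with
$$dL(\dot A)=\int_0^1\operatorname{tr}(\Pi A^{-1}\dot A)\,dx .$$
Here $\Pi(x)+\frac12$ is the projection onto the unstable direction along the stable one.

By (F1), $h_m\to0$, and the gaps with $N_\alpha\equiv m\alpha$ and $N_\alpha\equiv-m\alpha$ have the same height.

Write $w=e^{2\pi ix}$. Let $\mathcal X$ be the set of maps $A:\mathbb R/\mathbb Z\to SL_2(\mathbb R)$ of the form
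$$A=A_{-1}w^{-1}+A_0+A_1w,\qquad|\operatorname{tr}A_1|=1 .$$
It contains every $S_E$ with $E$ real. For $A\in\mathcal X$, the matrices $A_1$ and $A_{-1}=\overline{A_1}$ have rank one, because $\det A\equiv1$.

**Lemma 2.1.** If $A\in\mathcal X$ and $L(\alpha,A)>0$, then $(\alpha,A)$ is UH.

*Proof.* As $\operatorname{Im}x\to+\infty$, $wA$ tends to $A_{-1}$, whose eigenvalues have moduli $1$ and $0$. Hence $L(\alpha,A(\cdot+i\epsilon))-2\pi\epsilon\to0$.

By (F3), the right slope at $\epsilon=0$ is $0$ or $2\pi$. If it is $2\pi$, convexity forces $L(\alpha,A)=0$. So it is $0$, and (F3) applies. ∎

## 3. Non-coexistence and the ordering of the gaps

In this section $\alpha$ is fixed and omitted from the notation.

**Lemma 3.1.** The restriction of $L$ to $\mathcal X$ has no local maximum at a UH cocycle.

*Proof.* Let $A\in\mathcal X$ be UH, and consider the equation
$$W(x+\alpha)A(x)=A(x)W(x). \tag{2}$$
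Its continuous, $1$-periodic, complex matrix solutions are exactly the combinations $aI+b\Pi$ with $a,b\in\mathbb C$. Indeed, relative to the hyperbolic splitting, a nonzero off-diagonal part would grow exponentially in one time direction. The diagonal entries are invariant under $x\mapsto x+\alpha$, so they are constant.

The function $\Pi$ is not constant. Otherwise $A$ would be diagonal in a fixed real basis. Its diagonal entries would be real trigonometric polynomials with product $1$, hence constants, contradicting $A_1\ne0$. Since $\Pi$ is real, it has nonzero Fourier modes of both signs.

Suppose that $A$ is a local maximum. We construct a further solution of (2).

Consider $A\mapsto\det A$ as a map from matrix trigonometric polynomials of degree $\le1$ to scalar ones of degree $\le2$. Its differential $\dot A\mapsto\operatorname{tr}(A^{-1}\dot A)$ is onto. To see this, view the entries of $wA^{-1}$ as binary quadratic forms. They have no common zero on $\mathbb{CP}^1$, so their span contains two coprime quadratics, and these generate all quartic forms.

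Thus $\{\det A\equiv1\}$ is a manifold near $A$. Put $\tau=\operatorname{tr}A_1$. The Lagrange multiplier rule gives real numbers $(\kappa,\lambda)\neq(0,0)$ and a scalar trigonometric polynomial $f$ such that
$$\int_0^1\operatorname{tr}\big((\kappa\Pi-f)A^{-1}\dot A\big)\,dx=\lambda\big(\bar\tau\operatorname{tr}\dot A_1+\tau\operatorname{tr}\dot A_{-1}\big)$$
for all $\dot A$ of degree $\le1$. We allow $\kappa=0$ in case the constraint $|\tau|^2=1$ is degenerate. Therefore $Y=(\kappa\Pi-f)A^{-1}$ has Fourier coefficients
$$Y_0=0,\qquad Y_1=\lambda\tau I .$$

Let the subscript $+$ denote the part of a Fourier series with strictly positive modes. Since $\Pi$ solves (2),
$$YA=\kappa\Pi-f,\qquad AY=\kappa\Pi(\cdot+\alpha)-f .$$
Since $Y_0=0$, the products of $Y-Y_+$ with $A$ have no positive modes. The products of $Y_+$ with $A$ have no negative modes, and both have constant term $\lambda\tau A_{-1}$. Hence, with
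$$W=\kappa\Pi_++\lambda\tau A_{-1},$$
we have $Y_+A=W-f_+$ and $AY_+=W(\cdot+\alpha)-f_+$. The identity $A(Y_+A)=(AY_+)A$ now shows that $W$ solves (2).

So $W=aI+b\Pi$. As $W$ has no negative modes, $b=0$. Then $\kappa=0$ because $\Pi_+\neq0$, and $\lambda=0$ because $A_{-1}$ has rank one. This is a contradiction. ∎

We next describe how a sequence in $\mathcal X$ can escape to infinity. Call two cocycles *equivalent* if they differ by a translation of $x$ and a constant conjugation in $GL_2(\mathbb R)$. Equivalence preserves $\mathcal X$, the exponent and the label.

For real $t\ge0$, $e$, $g$ with $g^2+t^2e^2=1+t^2$, put $r=\sqrt{1+t^2}$ and
$$A_{t,e,g}(x)=\begin{pmatrix}(r+1)(e-\cos2\pi x)&-g-t\sin2\pi x\\ g-t\sin2\pi x&(r-1)(e+\cos2\pi x)\end{pmatrix}.$$
This matrix has determinant $1$ and trace $2re-2\cos2\pi x$, so it belongs to $\mathcal X$. For $t=0$ it is equivalent to $S_{2e}$.

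**Lemma 3.2.**

(a) Every UH element of $\mathcal X$ is equivalent to some $A_{t,e,g}$.

(b) Suppose $t>0$ and $A_{t,e,g}$ is UH with label $m\ge1$. Then some $A_{1/t,e',g'}$ is UH with the same exponent and with label $m-1$ or $m+1$.

(c) For each $T$, the parameters with $t\le T$ for which $A_{t,e,g}$ is UH with nonzero label form a bounded set.

*Proof.* (a) Suppose first that the range of $A_1$ is spanned by a real vector. After conjugation this vector is $(1,0)^T$, and the second row $(u,v)$ of $A$ is constant. The upper left entry is not constant, so $\det A=1$ forces $u\ne0$. Conjugation by $\begin{pmatrix}u&v\\0&1\end{pmatrix}$ makes the second row $(1,0)$. The result is a translate of some $S_E$.

Otherwise, conjugate so that the range of $A_1$ is spanned by $\xi=(1,-i)^T$. Let $R(x)$ be rotation by the angle $\pi x$, so that $R(x)\xi=e^{i\pi x}\xi$. Then
$$R(-x)A(x)=Be^{i\pi x}+\bar Be^{-i\pi x}$$
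for a constant matrix $B$. The determinant is $1$, so $B$ has rank one, say $B=pq^T$. The right side is therefore
$$(p,\bar p)\operatorname{diag}(e^{i\pi x},e^{-i\pi x})(q,\bar q)^T=PR(\pm x)Q$$
for some $P,Q\in SL_2(\mathbb R)$ and some sign. A UH cocycle has an invariant line field and so is homotopic to a constant. This fixes the sign:
$$A(x)=R(x)PR(-x)Q. \tag{3}$$

Write $P=P^c+P^a$, where $P^c$ is a multiple of a rotation and $P^a$ is symmetric and traceless. Put $t(P)=\|P^a\|$, which is half the difference of the singular values of $P$. We have $R(x)PR(-x)=P^c+R(2x)P^a$. Hence $|\operatorname{tr}A_1|=1$ means
$$t(P)\,t(Q)=1 .$$

Let $t=t(P)$. By conjugating with a rotation and moving a rotation from $Q$ into $P$, we may take $Q=\operatorname{diag}(s,1/s)$ with $s=(r+1)/t$. By translating $x$, we may take $P^a=\operatorname{diag}(-t,t)$. Write $P^c=\begin{pmatrix}te&-g\\g&te\end{pmatrix}$. Then $Q^{1/2}AQ^{-1/2}=A_{t,e,g}$.

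(b) Reverse the last step to reach the form (3) with $t(P)=t$. With $Z(x)=R(-x)Q$,
$$Z(x+\alpha)A(x)Z(x)^{-1}=R(-x)\,[R(-\alpha)Q]\,R(x)\,P .$$
Conjugation by $\operatorname{diag}(1,-1)$ puts this in the form (3), with $t(P)$ and $t(Q)$ exchanged. The map $Z$ is bounded, is projectively $1$-periodic, and has projective degree $-1$. It therefore preserves hyperbolicity and the exponent, and changes the label by one.

(c) For $t\le T$, the numbers $g$, $te$ and $(r-1)e$ are bounded. So all entries except the upper left one are bounded. If $|e|$ is large, the cone $|v_2|\le|v_1|$ is invariant and expanded. It then contains the unstable direction, and the label is $0$. ∎

**Proposition 3.3.** We have $h_1>h_2>\dots>0$. Moreover, if $A\in\mathcal X$ is UH with label $m\ge2$, then $L(A)<h_{m-1}$.

*Proof.* Fix $m\ge2$, and suppose that $\mathcal X$ has UH elements with label $m$. Let $\Lambda>0$ be the supremum of their exponents. By Lemma 3.1 it is not attained. Take a maximizing sequence $A_{t_j,e_j,g_j}$.

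If a subsequence of $(t_j)$ were bounded, Lemma 3.2(c) would give a limit in $\mathcal X$. By (F4) its exponent would be at least $\Lambda$. By Lemma 2.1 and (F4) it would be UH with label $m$. Then the supremum would be attained, so $t_j\to\infty$.

Apply Lemma 3.2(b) and repeat this compactness argument. The limit has $t=0$, so it is equivalent to some $S_E$. It is UH, with label $m\pm1$ and exponent $\Lambda$. By (F2), every UH element $A\in\mathcal X$ with label $m$ therefore satisfies
$$L(A)<\Lambda\le\max(h_{m-1},h_{m+1}). \tag{4}$$

In particular, $h_m<\max(h_{m-1},h_{m+1})$ whenever $m\ge2$ and $h_m>0$. If also $h_{m-1}\le h_m$, induction gives $h_m<h_{m+1}<h_{m+2}<\cdots$, contradicting $h_j\to0$. Hence $h_m>0$ implies $h_{m-1}>h_m$.

The set $\Sigma_\alpha$ is infinite and has measure zero, so it has infinitely many gaps. Thus infinitely many $h_m$ are positive, and the first assertion follows. The second then follows from (4). ∎

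This proves Theorem C(1).

## 4. Renormalization

**Proposition 4.1.** Let $\alpha>0$. There are a finite set $\mathcal E$ and a constant $C$ with the following property. Suppose $E\in[-4,4]\setminus\mathcal E$ and $(\alpha,S_E)$ is UH with label $m$. Then there is $A\in\mathcal X$ such that $(1/\alpha,A)$ is UH, has exponent $L_\alpha(E)/\alpha$, and has a label $n$ with $|n-\alpha m|\le C$.

*Proof.* Put $\omega=e^{2\pi i\alpha}$ and $\zeta=e^{2\pi ix/\alpha}$. In Steps 1 and 2, $E$ ranges over the complex disc $|E|<5$, and the constructions are holomorphic in $E$.

**Step 1. Solutions near $\pm i\infty$.** Let $v=E-w-w^{-1}$. On a small disc $|w|<r_0$, the contraction principle gives holomorphic solutions of
$$u_1(\omega w)=\frac1{v(w)-u_1(w)},\qquad u_2(w)=\frac1{v(w)-u_2(\omega w)},$$
both vanishing at $0$. Let $B(w)$ have columns $(1,u_1)^T$ and $(u_2,1)^T/(1-u_1u_2)$. Then $\det B=1$ and
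$$S_E(x)B(w)=B(\omega w)\operatorname{diag}(\lambda,\lambda^{-1}),\qquad \lambda=v-u_1=-w^{-1}\exp\sum_{k\ge1}p_kw^k ,$$
with $|p_k|\le Cr_0^{-k}$.

Let $l_k$ be the positive integer nearest to $k\alpha$. Then $l_k/\alpha\ge k/2$ and $|k\alpha-l_k|\le C|\omega^k-1|$. Define
$$\phi(x)=\sum_{k\ge1}p_k\,\frac{e^{2\pi ikx}-e^{2\pi il_kx/\alpha}}{\omega^k-1}.$$
The $k$-th term is bounded by $Cr_0^{-k}|x|e^{-\pi k\operatorname{Im}x}$. So for large $\operatorname{Im}x$ the series converges, $\phi(x)=O(|x|e^{-\pi\operatorname{Im}x})$, and $\phi(x+\alpha)-\phi(x)=\sum p_kw^k$.

Consequently
$$\chi(x)=\exp\big(-i\pi x^2/\alpha+i\pi x+i\pi x/\alpha+\phi(x)\big)$$
satisfies $\chi(x+\alpha)=\lambda\chi(x)$. The ratio $\rho(x)=\chi(x+1)/\chi(x)$ is $\alpha$-periodic, and
$$\rho=-\zeta^{-1}e^{\phi(x+1)-\phi(x)}=-\zeta^{-1}(1+O(\zeta)).$$

The matrix $F_+=B\operatorname{diag}(\chi,\chi^{-1})$ has determinant $1$ and satisfies
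$$F_+(x+\alpha)=S_E(x)F_+(x),\qquad F_+(x+1)=F_+(x)\operatorname{diag}(\rho,\rho^{-1}). \tag{5}$$
Near $-i\infty$, put $F_-(x,E)=\overline{F_+(\bar x,\bar E)}$.

**Step 2. A vector bundle.** The quotient of $\mathbb C\times\mathbb C^2$ by $(x,\xi)\mapsto(x+\alpha,S_E(x)\xi)$ is a vector bundle over $\{\zeta\in\mathbb C^*\}$. Extend it over $\zeta=0,\infty$ by declaring $F_+,F_-$ to be holomorphic frames.

This gives a holomorphic family of rank two bundles $\mathcal V_E$ on $\mathbb{CP}^1$ with trivial determinant. The global sections of $\mathcal V_E$ are the entire solutions of $\psi(x+\alpha)=S_E(x)\psi(x)$ for which $F_\pm^{-1}\psi$ is bounded near $\pm i\infty$.

By the Birkhoff–Grothendieck theorem, $\mathcal V_E\cong\mathcal O(k)\oplus\mathcal O(-k)$, where $k=\dim H^0(\mathcal V_E(-1))\ge0$. We use Grauert's semicontinuity and base change theorems [GR, Ch. 10]. In a holomorphic family over a disc, $\dim H^0$ is constant off a discrete set, and where it is locally constant the spaces of sections form a holomorphic vector bundle.

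Thus $k$ is constant on $[-4,4]$ outside a finite set $\mathcal E$, and there $H^0(\mathcal V_E(-k))$ varies holomorphically. From now on $E\in[-4,4]\setminus\mathcal E$.

**Step 3. The monodromy lies in $\mathcal X$.** We construct a real analytic matrix function $\Psi$ on $\mathbb R$, with positive constant determinant, such that
$$\Psi(x+\alpha)=\pm S_E(x)\Psi(x). \tag{6}$$
The matrix $M(x)=\Psi(x+1)^{-1}\Psi(x)$ is then $\alpha$-periodic. We will show that $A(y)=M(\alpha y)$ belongs to $\mathcal X$.

*Case $k=0$.* The space of sections is two-dimensional and invariant under $\psi\mapsto\overline{\psi(\bar x)}$. Let the columns of $\Psi$ be a real basis with determinant $1$.

The matrix $G=F_+^{-1}\Psi$ is holomorphic in $\zeta$ at $0$, with an invertible value $G_0$ there. By (5),
$$M(x)=G(x+1)^{-1}\operatorname{diag}(\rho^{-1},\rho)\,G(x).$$
As $\zeta\to0$, $\zeta M$ tends to $-G_0^{-1}\operatorname{diag}(0,1)G_0$, which has trace $-1$. By reality, $M$ also has a simple pole at $\infty$. Hence $A\in\mathcal X$.

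*Case $k\ge1$.* Up to a scalar, there is exactly one section vanishing to order $k$ at $\infty$, and it has no other zeros. Multiply it by $e^{i\pi kx/\alpha}$. We obtain a nowhere vanishing entire function $\psi$ with
$$\psi(x+\alpha)=(-1)^kS_E(x)\psi(x),\qquad F_\pm^{-1}\psi=O(e^{-\pi k|\operatorname{Im}x|/\alpha}).$$
These properties determine $\psi$ up to a scalar, so we may take it real.

By (5), the entire $\alpha$-periodic function $\delta=\det(\psi(x+1),\psi(x))$ is bounded. Hence it is constant.

Near $+i\infty$, choose a nonzero component $f$ of $B^{-1}\psi=\operatorname{diag}(\chi,\chi^{-1})F_+^{-1}\psi$. Each component of $F_+^{-1}\psi$ is $\zeta^{k/2}$ times a holomorphic function of $\zeta$. Therefore
$$f(x+1)/f(x)=u\,\zeta^{\pm1}(1+O(\zeta)),\qquad|u|=1. \tag{7}$$

If $\delta=0$, then $\psi(x+1)=a(x)\psi(x)$, where $a$ is entire, zero-free, real and $\alpha$-periodic. By (7) and reality, $a$ has either zeros at both $\zeta=0,\infty$ or poles at both. It has no other zeros or poles, which is impossible.

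So $\delta\neq0$. Since $\delta$ is constant,
$$\psi(x+1)+\psi(x-1)=b(x)\psi(x)$$
with $b$ entire, real and $\alpha$-periodic. By (7), $b$ has a simple pole at $\zeta=0$ whose coefficient has modulus $1$. By reality the same holds at $\infty$.

Take $\Psi(x)=(\psi(x),\pm\psi(x-1))$, with the sign that makes the determinant positive. Then $M=\begin{pmatrix}0&\mp1\\\pm1&b\end{pmatrix}$, and $A\in\mathcal X$.

In both cases, $\Psi$ is determined up to a constant right factor of positive determinant. It can be chosen locally continuously in $E$.

**Step 4. The exponent.** Let $(\alpha,S_E)$ be UH with unstable direction $U$. By (6), $U'(x)=\Psi(x)^{-1}U(x)$ is $\alpha$-periodic. Since $U$ is $1$-periodic, $M(x)U'(x)=U'(x+1)$.

Let $\xi(x)$ be a unit vector in $U(x)$, and put $q(x)=\log\|\Psi(x)^{-1}\xi(x)\|$. By (6),
$$q(x+\alpha)=q(x)-\log\|S_E(x)\xi(x)\|.$$
Unique ergodicity gives $q(x)/x\to-L_\alpha(E)/\alpha$ as $x\to+\infty$.

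The $j$-th iterate of $M$ multiplies lengths in $U'(x)$ by $e^{q(x+j)-q(x)}$. Thus $L(1/\alpha,A)=L_\alpha(E)/\alpha$. By Lemma 2.1, $(1/\alpha,A)$ is UH, and its stable direction is $y\mapsto U'(\alpha y)$.

**Step 5. The label.** Identify $\mathbb{RP}^1$ with $\mathbb R/\mathbb Z$, and use hats for continuous lifts to $\mathbb R$. Choose $\hat S_E(x)$ continuously in $(E,x)$. It is $1$-periodic in $x$, because $S_E$ is homotopic to a constant. So it moves points by at most a constant $C_1$ for $E\in[-4,4]$.

There are integers $j,j'$ with
$$\hat\Psi(x+\alpha)=\hat S_E(x)\circ\hat\Psi(x)+j,\qquad \hat U(x+\alpha)=\hat S_E(x)(\hat U(x))+j'.$$
The integer $j$ does not depend on the choice of $\Psi$ or of its lift. It is locally constant on $[-4,4]\setminus\mathcal E$, and hence bounded.

Subtract $\hat U(x)$ from the second identity and integrate over $[0,1]$. This gives $|\alpha\deg U-j'|\le C_1$.

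Finally, $\hat U'=\hat\Psi^{-1}(\hat U)$ satisfies $\hat U'(x+\alpha)=\hat U'(x)+j'-j$. Therefore $n=|j'-j|=\alpha m+O(1)$. ∎

**Proof of Theorem C(2).** The second implication is the first with $\alpha$ and $\beta$ exchanged, so we prove the first.

Suppose $\alpha>0$ and $\beta=1/\alpha$, so that $\theta=\alpha$. Enlarge the constant in Proposition 4.1 by one. If $1\le n\le\alpha m-C$, then the cocycle supplied by that proposition has label at least $n+1$. Proposition 3.3 gives $L_\alpha(E)/\alpha<h_n(1/\alpha)$ for all but finitely many $E$ in the $m$-th gap. By continuity, $h_m(\alpha)\le\alpha h_n(1/\alpha)$.

For $\beta=\pm\alpha+j$ with $j\in\mathbb Z$, we have $\theta=1$, and the implication follows from Theorem C(1).

These substitutions generate all those in (1), and $\theta$ is multiplicative under composition. The implication is preserved under composition, with a larger constant: use $\lfloor\theta m-C\rfloor$ as the intermediate index. ∎

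## 5. From gap heights to dimension

This section uses only potential theory and conformal mapping.

Call a continuous, nondecreasing, nonconstant function $N:\mathbb R\to\mathbb R$ an *equilibrium function* if $dN$ has compact support $K$ and the potential
$$L(z)=\int\log|z-t|\,dN(t)$$
is continuous on $\mathbb C$ and vanishes on $K$. Then $L>0$ off $K$. On each bounded gap of $K$, $L$ is strictly concave. We call its unique critical point there the *crest* of the gap.

Let $[N_-,N_+]$ be the range of $N$. Define the *height function* by
$$h(\nu)=\max\{L(x):N(x)=\nu\}\quad(N_-<\nu<N_+),\qquad h(N_\pm)=\infty .$$
For each $y>0$, the set $\{h\ge y\}$ is finite.

If $h(\nu)=0$, then $N^{-1}(\nu)$ is a single point $X(\nu)\in K$. For such $\nu$, let $\ell_h(\nu,y)$ be the length of the component of $\{h<y\}$ containing $\nu$.

**Theorem 5.1.** Let $N,\tilde N$ be equilibrium functions, and let $I$ be an open interval contained in both ranges. Assume that:

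- $h$ and $\tilde h$ have the same zeros in $I$;
- there is $C_0$ such that each $y>0$ lies strictly between $h(\nu)$ and $\tilde h(\nu)$ for at most $C_0$ points $\nu\in I$.

Then there is a set $G\subset I\cap\{h=0\}$ such that $K\cap N^{-1}(I\setminus G)$ and $\tilde K\cap\tilde N^{-1}(I\setminus G)$ have Hausdorff dimension zero, and the map $X(\nu)\mapsto\tilde X(\nu)$, $\nu\in G$, is countably bi-Lipschitz.

We will deform both sets until their height functions agree on $I$, controlling the distortion along the way.

### 5.1 Three estimates

**Lemma 5.2.** If a Borel set $B$ has Hausdorff dimension zero, so does $K\cap N^{-1}(B)$.

*Proof.* Otherwise Frostman's lemma gives $s>0$ and a probability measure $\sigma$ on $K\cap N^{-1}(B)$ with $\sigma(J)\le C|J|^s$ for all intervals $J$.

Let $\sigma(J)=3a>0$. Split $J$ into three consecutive intervals of mass $a$, and let $J'$ be the middle one. Each has length at least $R=(a/C)^{1/s}$.

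For $x\in K$ and $0<r\le1$, Harnack's inequality gives $L(x+ir)\ge rL(x+i)\ge c_0r$. Since $L(x)=0$,
$$c_0r\le\frac12\int\log\Big(1+\frac{r^2}{(x-t)^2}\Big)\,dN(t).$$
Take $x\in K\cap J'$ and $r=\epsilon R^2$, with $\epsilon$ small and fixed. The points $t\notin J$ contribute at most $Cr^2/R^2\le c_0r/2$.

Now integrate in $x$ against $\sigma|_{J'}$. The integral $\int\log(1+(x-t)^{-2})\,d\sigma(x)$ is bounded uniformly in $t$. Hence
$$|N(J)|\ge c\,ar=c'a^{1+2/s}.$$
So $N_*\sigma$ gives every interval of length $\delta$ mass at most $C\delta^{s/(s+2)}$. Since $N_*\sigma$ is carried by $B$, this contradicts $\dim_HB=0$. ∎

**Lemma 5.3.** For all $x\in K$ outside a set of Hausdorff dimension zero, $\nu=N(x)$ is a zero of $h$ with the following property. For every $\eta>0$ there is $c>0$ such that $\ell_h(\nu,y)\ge cy^{1+\eta}$ for $0<y\le1$.

*Proof.* Discard the countably many endpoints of gaps, including the unbounded gaps. Also discard the points where $dN$ has lower local dimension zero; these form a set of dimension zero [Fa, Ch. 2]. At a remaining point $x$, there are $C,\kappa>0$ with $N(x+r)-N(x-r)\le Cr^\kappa$ for all $r>0$.

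Let $(\nu_0,\nu_1)$ be the component of $\{h<y\}$ containing $\nu$, and let $\ell$ be its length. If one endpoint is $N_\pm$, then $\ell$ is bounded below independently of $y$. Otherwise let $c_0<x<c_1$ be the crests at $\nu_0,\nu_1$.

Write $L=L_{\rm in}+L_{\rm out}$, the potentials of the parts of $dN$ inside and outside $[c_0,c_1]$. Put $\Delta=\operatorname{diam}K$. Then $L_{\rm out}(c_i)\ge y-\ell\log\Delta$ for $i=0,1$. By concavity, the same bound holds for $L_{\rm out}(x)=-L_{\rm in}(x)$. Hence, for every $0<\epsilon<1$,
$$y\le\int_{c_0}^{c_1}\log\frac{\Delta}{|x-t|}\,dN(t)\le\int_0^\Delta\min(\ell,Cr^\kappa)\,\frac{dr}r\le C_\epsilon\,\ell^{1-\epsilon}.$$
This gives the claim. ∎

Suppose $h(\nu)=0<h(\nu_0)<\infty$, and let $c$ be the crest at $\nu_0$. Define
$$D(\nu,\nu_0)=\int\Big(\frac{X(\nu)-c}{t-c}\Big)^2dN(t).$$

**Lemma 5.4.** There is an absolute constant $c_*>0$ such that, with $y=h(\nu_0)$,
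$$D(\nu,\nu_0)\ge|\nu-\nu_0|,\qquad D(\nu,\nu_0)\ge c_*\min\big(y,\ \ell_h(\nu,y/2)\big).$$

*Proof.* Put $x=X(\nu)$ and $v(t)=(x-c)/(t-c)$. For $1\le r\le2$, put $x_r=c+r(x-c)$. Between $c$ and $x_r$ we have $|v|\ge1/r$, so
$$|N(x_r)-\nu_0|\le r^2D. \tag{8}$$
Taking $r=1$ gives the first inequality.

Since $L'(c)=0$, we have $\int v\,dN=0$. Thus
$$L(x_r)-y=\int\big(\log|1-rv|+rv\big)\,dN .$$
The function $v\mapsto\int_1^2(\log|1-rv|+rv)\,dr$ is continuous, is $O(v^2)$ at $0$, and is $O(|v|)$ at infinity. So it is at least $-C_2v^2$ for an absolute constant $C_2$. Hence $L(x_r)\ge y-C_2D$ for some $r\in[1,2]$.

If $C_2D>y/2$, we are done. Otherwise $h(N(x_r))\ge y/2$. Since $\nu$ lies between $\nu_0$ and $N(x_r)$, (8) gives $\ell_h(\nu,y/2)\le4D$. ∎

### 5.2 Raising one height

On the upper half-plane $\mathbb C_+$, define
$$\Theta(z)=N_++\frac i\pi\int\log(z-t)\,dN(t). \tag{9}$$
It extends continuously to $\mathbb R$, where it equals $N+iL/\pi$. It maps $\mathbb C_+$ conformally onto the *comb domain*
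$$\Omega_h=\{\nu+iy:\ N_-<\nu<N_+,\ y>h(\nu)/\pi\}.$$

This is classical [EY], and we recall the reason. We have $\operatorname{Re}\Theta'>0$, so $\Theta$ is injective and each level set $\{\operatorname{Re}\Theta=\nu\}$ is a graph over the positive imaginary axis. This curve starts at $X(\nu)$ if $h(\nu)=0$, and at the crest otherwise. Along it, $\operatorname{Im}\Theta$ increases from $h(\nu)/\pi$ to infinity.

**Lemma 5.5.** Let $0<h(\nu_0)<y_1<\infty$. There are equilibrium functions $N_y$, $h(\nu_0)\le y\le y_1$, starting at $N$ and with the same range, such that the height function of $N_y$ equals $y$ at $\nu_0$ and equals $h$ elsewhere. For distinct zeros $\nu,\nu'$ of $h$,
$$\Big|\frac{d}{dy}\log|X_y(\nu)-X_y(\nu')|\Big|\le\frac1{2D_y(\nu,\nu_0)}+\frac1{2D_y(\nu',\nu_0)} .$$

*Proof.* The $\Theta$-preimage of the segment from $\nu_0+ih(\nu_0)/\pi$ to $\nu_0+iy_1/\pi$ is a simple arc $\Gamma$ in $\mathbb C_+$ starting at the crest. Parametrize it by half-plane capacity $\tau$. Let $g_\tau:\mathbb C_+\setminus\Gamma(0,\tau]\to\mathbb C_+$ be the conformal map with $g_\tau(z)=z+\tau/z+O(z^{-2})$.

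By Loewner's theorem [Lw, §4.1], the image $c_\tau\in\mathbb R$ of the tip is continuous in $\tau$, and
$$\partial_\tau g_\tau(x)=\frac1{g_\tau(x)-c_\tau},\qquad x\in K .$$

The map $\Theta\circ g_\tau^{-1}$ is continuous on $\overline{\mathbb C_+}$. Its real part on $\mathbb R$ is a nondecreasing function $N^\tau$, with $dN^\tau=(g_\tau)_*dN$. A bounded harmonic function is determined by its boundary values. Together with the normalization at infinity, this shows that $\Theta\circ g_\tau^{-1}$ is given by (9) with $N^\tau$ in place of $N$.

So $N^\tau$ is an equilibrium function. Only its height at $\nu_0$ has changed, and the crest there is $c_\tau$. That height is
$$y(\tau)=\int\log|c_\tau-g_\tau(t)|\,dN(t).$$
The crest is a nondegenerate critical point, so $c_\tau$ is $C^1$ and its motion does not contribute to $y'$. Therefore
$$y'(\tau)=\int(g_\tau(t)-c_\tau)^{-2}\,dN(t)>0 .$$

For distinct $x,x'\in K$, Loewner's equation gives
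$$\partial_\tau\log|g_\tau(x)-g_\tau(x')|=-\frac1{(g_\tau(x)-c_\tau)(g_\tau(x')-c_\tau)} .$$
Take $x=X(\nu)$ and $x'=X(\nu')$, and use $y$ as the parameter. The derivative in the statement then has modulus $\big(D_y(\nu,\nu_0)D_y(\nu',\nu_0)\big)^{-1/2}$, which gives the inequality. ∎

### 5.3 Proof of Theorem 5.1

On $I$, put $H=\max(h,\tilde h)$ and $H_0=\min(h,\tilde h)$. Both are bounded. For a zero $\nu$ of $H$, let $\ell(\nu,y)$ be the length of the component of $I\cap\{H<y\}$ containing $\nu$. For $\eta>0$, put
$$V_\eta(\nu)=\sum_{\nu_0\in I}\ \int_{H_0(\nu_0)}^{H(\nu_0)}\frac{dy}{(|\nu-\nu_0|+y)^{1+\eta}} .$$

Let $G_{\eta,M}$ be the set of zeros $\nu\in I$ of $H$ such that
$$V_\eta(\nu)\le M,\qquad \ell(\nu,y)\ge y^{1+\eta}/M\quad\text{for }0<y\le1. \tag{10}$$
Let $G$ be the union of these sets over rational $\eta\in(0,1)$ and integers $M\ge1$. This definition is symmetric in $N$ and $\tilde N$.

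**Step 1. The exceptional sets have dimension zero.** Let $\sigma$ be a probability measure with $\sigma(J)\le C|J|^s$ for all intervals $J$, where $\eta<s\le1$. Then
$$\int(|\nu-\nu_0|+y)^{-1-\eta}\,d\sigma(\nu)\le Cy^{s-1-\eta}.$$
By the second hypothesis of the theorem,
$$\int V_\eta\,d\sigma\le CC_0\int_0^{\sup H}y^{s-1-\eta}\,dy<\infty .$$
Frostman's lemma gives $\dim_H\{V_\eta=\infty\}\le\eta$. So $B=\bigcap_\eta\{V_\eta=\infty\}$ has dimension zero. By Lemma 5.2, so does $K\cap N^{-1}(B)$.

Let $x\in K\cap N^{-1}(I)$ lie outside this set and outside the exceptional set of Lemma 5.3. Put $\nu=N(x)$, and choose a rational $\eta\in(0,1)$ with $V_\eta(\nu)<\infty$.

For small $y$, every $\nu_0$ with $|\nu_0-\nu|\le y$ and $H(\nu_0)\ge y$ satisfies $h(\nu_0)\ge y/2$. Otherwise its term in $V_\eta(\nu)$ would be at least $(y/2)(2y)^{-1-\eta}$, which exceeds $V_\eta(\nu)$ when $y$ is small. Hence, for small $y$,
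$$\ell(\nu,y)\ge\min\big(y,\ \ell_h(\nu,y/2)\big).$$
By Lemma 5.3, (10) holds for some $M$. So $\nu\in G$.

This proves that $K\cap N^{-1}(I\setminus G)$ has dimension zero. The same argument applies to $\tilde N$.

**Step 2. Raising all heights to $H$.** List the points of $I$ at which $h<H$. By the first hypothesis, $h>0$ at these points. Raise their heights to $H$ one at a time by Lemma 5.5. This gives equilibrium functions $N_0=N,N_1,N_2,\dots$; if the list is finite, let the sequence be eventually constant.

Every intermediate height function is at most $H$ on $I$. So for $\nu\in G_{\eta,M}$, Lemma 5.4 and (10) give
$$D_y(\nu,\nu_0)\ge c\,(|\nu-\nu_0|+y)^{1+\eta}$$
throughout the process. The constant $c$ depends only on $\eta$, $M$, $|I|$ and $\sup H$.

Integrate the inequality of Lemma 5.5, sum over the raised heights, and use $V_\eta\le M$. For all $k$ and all distinct $\nu,\nu'\in G_{\eta,M}$, we obtain
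$$e^{-M/c}\le\frac{|X_k(\nu)-X_k(\nu')|}{|X(\nu)-X(\nu')|}\le e^{M/c}. \tag{11}$$

We now pass to the limit. Let $\Delta_k$ be the diameter of the support of $dN_k$. Integrating its potential against the equilibrium measure of the convex hull shows that $(N_+-N_-)\log(\Delta_k/4)$ is at most the largest gap height. Thus $\Delta_k$ is bounded.

After translating the supports and passing to a subsequence, $dN_k$ converges weakly to a compactly supported measure. The maps $\Theta_k$ converge locally uniformly to the corresponding function $\Theta_\infty$ in (9).

The domains $\Theta_k(\mathbb C_+)$ decrease to the comb domain with heights $H$ on $I$ and $h$ elsewhere. By Carathéodory's kernel theorem, $\Theta_\infty$ maps $\mathbb C_+$ conformally onto this domain. Its boundary is locally connected, since only finitely many slits exceed any given height. So $\Theta_\infty$ extends continuously to $\mathbb R$ [Po, Chs. 1–2].

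It follows that the limit is an equilibrium function $N_\infty$ whose height function equals $H$ on $I$. At each zero $\nu$ of $H$, the set $N_\infty^{-1}(\nu)$ is a single point, so $X_k(\nu)\to X_\infty(\nu)$. Thus (11) also holds for $X_\infty$.

Construct $\tilde N_\infty$ from $\tilde N$ in the same way.

**Step 3. The two limits differ by an analytic map.** The two limiting comb domains coincide over $I$. Hence $\Phi=\tilde\Theta_\infty^{-1}\circ\Theta_\infty$ is holomorphic, with positive imaginary part, on an upper neighbourhood of the open interval $N_\infty^{-1}(I)$.

As $z$ approaches a point of this interval, $\Theta_\infty(z)$ approaches a finite boundary point of both comb domains. So $\operatorname{Im}\Phi(z)\to0$. By Schwarz reflection, $\Phi$ extends analytically across the interval. There $\Phi'>0$, because $\operatorname{Im}\Phi>0$ above it.

By continuity, $\tilde N_\infty\circ\Phi=N_\infty$ on the interval. Hence $\tilde X_\infty=\Phi\circ X_\infty$ on $G$.

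Combine this with (11) for both deformations. The map $X(\nu)\mapsto\tilde X(\nu)$ is then bi-Lipschitz for $\nu\in G_{\eta,M}\cap I'$, whenever $I'\subset I$ is a compact interval. Countably many such sets cover $G$. ∎

## 6. Proofs of Theorems B and A

**Proof of Theorem B.** By (F1), $N=N_\alpha$ and $\tilde N=\gamma+\theta N_\beta$ are equilibrium functions. By (F2) and Theorem C(1), both height functions are positive on $I$ exactly at the points of
$$\mathbb Z+\alpha\mathbb Z=\gamma+\theta(\mathbb Z+\beta\mathbb Z).$$
This is the first hypothesis of Theorem 5.1.

Write such a point of $I$ as
$$\nu=m\alpha+j=\gamma+\theta(n\beta+j'),\qquad m,n,j,j'\in\mathbb Z .$$
It is determined by $m$, and
$$h(\nu)=h_{|m|}(\alpha),\qquad\tilde h(\nu)=\theta h_{|n|}(\beta).$$

Comparing coefficients of $\alpha$ gives $m=\pm(na+j'c)+O(1)$. Since $0<n\beta+j'<1$, we have $j'=-n\beta+O(1)$. Also $|a-c\beta|=1/\theta$. Hence $|n|=\theta|m|+O(1)$.

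Put $h_k=\infty$ for $k\le0$. By Theorem C, there is an integer $C'$, independent of $\nu$, such that both $h(\nu)$ and $\tilde h(\nu)$ lie in
$$\big[\,h_{|m|+C'}(\alpha),\ h_{|m|-C'}(\alpha)\,\big].$$

Given $y>0$, let $k$ be the largest integer with $h_k(\alpha)>y$. If $y$ lies strictly between $h(\nu)$ and $\tilde h(\nu)$, the ordering of the heights forces
$$|m|-C'\le k<|m|+C' .$$
At most $4C'$ integers $m$ satisfy this. So the second hypothesis of Theorem 5.1 holds, and that theorem gives the conclusion. ∎

**Proof of Theorem A.** Assume (1), and let $J$ be an open interval meeting $\Sigma_\beta$. The interior $I'$ of $N_\beta(J)$ is nonempty, and $N_\beta^{-1}(I')\subset J$.

Since $\mathbb Z+\alpha\mathbb Z$ is dense, the countably many intervals $(\gamma+\theta I')\cap(0,1)$, with $\gamma\in\mathbb Z+\alpha\mathbb Z$, cover $(0,1)$. By Theorem B, the part of $\Sigma_\alpha$ over each of them has dimension at most $\dim_H(\Sigma_\beta\cap J)$. These parts cover $\Sigma_\alpha$ except for its two extreme points. Therefore
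$$\dim_H\Sigma_\alpha\le\dim_H(\Sigma_\beta\cap J)\le\dim_H\Sigma_\beta .$$
Exchanging $\alpha$ and $\beta$ proves part 1. Taking $\beta=\alpha$ proves part 3.

For part 2, note that Hausdorff content is upper semicontinuous on compact sets in the Hausdorff metric. With (F1), this shows that $\alpha\mapsto\dim_H\Sigma_\alpha$ is a Borel function. By part 1, it is $1$-periodic and invariant under the Gauss map $\alpha\mapsto\{1/\alpha\}$. The Gauss map is ergodic for a measure equivalent to Lebesgue measure, so the function is constant almost everywhere. ∎
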